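\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSO}{PSO}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Horocycles in degenerate hyperbolic 3-manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

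\keywords{Unipotent flows, Kleinian groups, degenerate ends, random walks.}
\subjclass[2020]{37A17, 30F40, 57K32}

\begin{abstract}
We consider the one-parameter unipotent flow on the frame bundle of an
infinite volume hyperbolic $3$-manifold with finitely generated
fundamental group whose limit set is the whole sphere. If there are
cusps, we assume that the ends are incompressible. We show that
Ratner's orbit closure theorem holds for every horocycle based at a
conical limit point. For a random doubly degenerate manifold we find
all the dense horocycles: they are exactly those which exit both ends.
\end{abstract}

\maketitle

\section{Introduction}

Let $M = \Gamma \backslash \HH^3$ be a hyperbolic $3$-manifold, where
$\Gamma$ is a torsion free discrete subgroup of $G = \PSL_2(\C)$. The
frame bundle of $M$ is $\cF = \Gamma \backslash G$. Let $H =
\PSL_2(\R)$, set
\[
n_z = \begin{pmatrix} 1 & z \\ 0 & 1 \end{pmatrix}, \qquad
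u_t = n_t, \qquad v_r = n_{ir}, \qquad
a_s = \begin{pmatrix} e^{s/2} & 0 \\ 0 & e^{-s/2} \end{pmatrix},
\]
for $z \in \C$ and $t, r, s \in \R$, and let $N$, $U$, $V$ and $A$ be
the corresponding subgroups. The orbits of $U$, $N$ and $H$ in $\cF$
project to horocycles, horospheres and geodesic planes in $M$. We also
call a $U$-orbit a \emph{horocycle}, and we call a closed $H$-orbit a
\emph{closed plane}. A frame $x$ is \emph{conical} if $x a_s$ returns
to some compact set at arbitrarily large times $s$, that is, if its
horocycle is based at a conical limit point. If $M$ has finite volume,
Ratner's theorem \cite{Rat} implies that the closure of the horocycle
through a conical frame is either $\cF$, or a translate $yHv$ of a
closed plane by an element $v \in V$. The set $yHv$ projects to a
surface equidistant from a properly immersed totally geodesic surface.

It is a basic problem to decide which infinite volume manifolds share
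this rigidity. McMullen, Mohammadi and Oh \cite{MMO1} classified
horocycle closures in convex cocompact manifolds whose limit set is a
round Sierpi\'nski carpet. Lee and Oh \cite{LO} extended this to higher
dimensions, and Kim and Lee \cite{KL} allowed cusps. All of these
manifolds are geometrically finite. For a general Zariski dense group,
Maucourant and Schapira \cite{MS} showed that some horocycle is dense
in the non-wandering set.

This paper treats the problem for manifolds all of whose ends are
geometrically infinite. We say that $M$ is \emph{degenerate} if it has
infinite volume, $\Gamma$ is finitely generated, and the limit set of
$\Gamma$ is the whole sphere. If $M$ has cusps, we also require its
relative compact core to have incompressible boundary away from the
cusps. Examples include all doubly degenerate surface groups, in
particular the fiber groups of finite volume hyperbolic $3$-manifolds,
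and all degenerate handlebody groups without parabolics. Lecuire and Mj
\cite{LM} began the study of unipotent orbits in degenerate manifolds
with the case of horospheres. Mj \cite{Mj2} studied geodesic planes,
and showed, when the core is incompressible, that a minimal closed
$H$-invariant set is a closed plane or is everything. For horocycles we
prove the following result.

\begin{theorem}\label{main}
Let $M$ be a degenerate hyperbolic $3$-manifold, and let $x \in \cF$ be
a conical frame. Then either
\begin{enumerate}
\item $xU$ is dense in $\cF$, or
\item $\overline{xU} = yHv$, for a closed plane $yH$ and some $v \in V$.
\end{enumerate}
\end{theorem}

Some hypothesis on $x$ is necessary, even if closed horocycles are
added to the list, see Remark \ref{sharp}. To describe the obstruction
to density, say that a horocycle $xU$ is \emph{escaping} if every
compact subset of $\cF$ is disjoint from $xUa_s$ for all sufficiently
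large $s$. An escaping horocycle is clearly not dense.

\begin{theorem}\label{criterion}
In a degenerate hyperbolic $3$-manifold, a horocycle which is not
escaping is either dense, or its closure contains a translate $yHv$ of
a closed plane. In particular, if there are no closed planes, then a
horocycle is dense if and only if it is not escaping.
\end{theorem}

The last statement applies to typical doubly degenerate manifolds. Let
$S$ be a closed orientable surface of genus at least two. Almost every
bi-infinite sample path $\omega$ of a random walk on the mapping class
group $\Mod(S)$ converges to a pair of filling laminations. These are
the ending laminations of a unique doubly degenerate manifold
$M_\omega$, which is homeomorphic to $S \times \R$. A horocycle
\emph{exits} an end if its projection meets every neighbourhood of that
end.

\begin{theorem}\label{random}
Let $\mu$ be a probability distribution on $\Mod(S)$ whose support
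generates $\Mod(S)$ as a semigroup. For almost every bi-infinite sample
path $\omega$, the manifold $M_\omega$ has no closed planes, and a
horocycle is dense in its frame bundle if and only if it exits both
ends.
\end{theorem}

We do not describe the closures of escaping horocycles. Nor do we
determine the whole closure in the second alternative of Theorem
\ref{criterion} when the frame is not conical.

We outline the argument. The difficulty in infinite volume is to make a
horocycle return to a compact set at prescribed scales. In \cite{MMO2,
MMO1} such returns come from the way in which circles meet a
Sierpi\'nski carpet. Here they come from a compact set in $M$ which
meets every geodesic half-plane, and we find this set using Mj's
description of the Cannon--Thurston map \cite{Mj1}. Passing close to
this set is an open condition, and is detected by a bounded piece of
the half-plane. By compactness it holds uniformly, and it can then be
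repeated indefinitely. Given the returns, we use Margulis' method of
minimal sets and polynomial drift \cite{Mar, DM}, with minimality taken
relative to a compact set as in \cite{MMO2}. This first proves Theorem
\ref{main} for frames whose geodesic rays are bounded. A quantitative
isolation property of closed planes then extends it to conical frames.
For Theorem \ref{random} we show that almost surely no non-trivial
element of $\pi_1 M_\omega$ has real trace.

\section{Kleinian preliminaries}

Throughout, $M$ is a degenerate manifold. We use the upper half-space
model with basepoint $o = (0,1) \in \C \times \R_{>0}$, so that $n_z
a_s o = (z, e^s)$, and the frame $\Gamma g$ lies over the point $\Gamma
g o$. Let $m_\theta \in G$ be the rotation $z \mapsto e^{i \theta} z$.
We have the relations
\[
a_s n_z = n_{e^s z} a_s \quad \text{and} \quad
m_\theta n_z = n_{e^{i\theta} z} m_\theta .
\]
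A \emph{half-plane} is the closure of one side of a geodesic in a
totally geodesic plane of $\HH^3$. The geometry of the ends enters the
proofs of Theorems \ref{main} and \ref{criterion} only through the
following statement.

\begin{proposition}\label{halfplane}
There is a compact set $K \subset M$ which meets the image of every
half-plane.
\end{proposition}

We postpone the proof to Section \ref{section:halfplane}. Fix such a
set $K$, and let $D(x)$ be the distance from the footpoint of a frame
$x$ to $K$. The function $D$ is continuous and proper, and
\[
|D(x n_z) - D(x)| \le |z|, \qquad |D(x a_s) - D(x)| \le |s|.
\]
The sets
\[
W_R = \{ x \in \cF \mid D(x a_s) \le R \text{ for all } s \ge 0 \}
\]
are compact. A frame is \emph{bounded} if it lies in some $W_R$. Bounded
frames are conical. Both properties are invariant under $AN$, because
for $b \in AN$ the elements $a_{-s} b a_s$ remain bounded as $s \to
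\infty$.

We use two known density theorems. The first is a special case of
\cite[Corollary 3.2]{MS}; see also Ferte \cite{Fer}.

\begin{theorem}\label{horosphere}
If the limit set of $\Gamma$ is the whole sphere, and $w$ is a bounded
frame, then $wN$ is dense in $\cF$.
\end{theorem}

The second is due to Hedlund \cite{Hed}; see also \cite[Chapter
V]{Dal}. It does not require finite generation.

\begin{theorem}\label{hedlund}
Let $\Delta < H$ be a Fuchsian group whose limit set is the whole
circle. If $z \in \Delta \backslash H$, and $z a_s$ returns to a compact
set at arbitrarily large times, then $zU$ is dense in $\Delta
\backslash H$.
\end{theorem}

Closed planes in $M$ usually have infinite area, but Theorem
\ref{hedlund} still applies to them.

\begin{lemma}\label{closedplane}
Let $yH$ be a closed plane, and let $v \in V$. Then the stabilizer
$\Delta$ of $y$ in $H$ has limit set the whole circle, and
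$\overline{zU} = yHv$ for every conical frame $z \in yHv$.
\end{lemma}

\begin{proof}
As the orbit is closed, the orbit map $\Delta \backslash H \to yH$ is a
homeomorphism, so $D$ is a proper function on $\Delta \backslash H$. By
Proposition \ref{halfplane}, there is a compact subset of $\HH^2$ whose
$\Delta$-orbit meets every half-plane in $\HH^2$. This gives the first
statement. The second follows by applying Theorem \ref{hedlund} to the
conical frame $z v^{-1}$, as $v$ commutes with $U$.
\end{proof}

Finally, we record the polynomial drift lemma of Margulis \cite{Mar,
DM} in the form in which we need it.

\begin{lemma}\label{drift}
Let $G$ act linearly on a finite dimensional real normed space. Let
$p_n \to p$ be vectors such that $U$ fixes $p$, but fixes none of the
$p_n$, and let $\e > 0$. For large $n$, let $T_n$ be the least positive
number such that
\[
\max_{|t| \le T_n} \| u_{-t} p_n - p \| = \e .
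\]
Then $T_n \to \infty$, and along a subsequence the maps $\tau \mapsto
u_{-T_n \tau} p_n$ converge, locally uniformly on $\R$, to a
non-constant polynomial $\phi$ all of whose values are fixed by $U$.
\end{lemma}

\begin{proof}
The maps $t \mapsto u_{-t} p_n$ are non-constant polynomials of bounded
degree which converge locally uniformly to the constant $p$. So $T_n$
is defined and tends to infinity. The rescaled polynomials are
uniformly bounded on $[-1,1]$, so a subsequence converges. The limit
has $\phi(0) = p$ and $\max_{[-1,1]} \| \phi - p \| = \e$. Finally,
$u_t \phi(\tau) = \lim u_{-T_n(\tau - t/T_n)} p_n = \phi(\tau)$.
\end{proof}

We apply this to two representations. The Lie algebra of $G$ splits
$H$-invariantly as $\mathfrak{sl}_2(\R) \oplus \fr$, where $\fr = i \,
\mathfrak{sl}_2(\R)$. Every element of $G$ near the identity can be
written as $h \exp(\xi)$, and also as $\exp(\xi) h$, with $h \in H$ and
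$\xi \in \fr$ small. The vectors of $\fr$ fixed by $U$ are the real
multiples of the vector $E$ with $\exp(rE) = v_r$. So for a sequence
$\xi_n \to 0$ in $\fr \setminus \R E$, the limit in Lemma \ref{drift}
is $q(\tau) E$, where $q$ is a non-constant real polynomial.

For the second representation, let $G$ act on Hermitian matrices by $Q
\mapsto g Q g^*$. The stabilizer of $Q_0 = \left( \begin{smallmatrix} 0
& i \\ -i & 0 \end{smallmatrix} \right)$ is $H$, and the stabilizer of
$E$ in the adjoint representation is $N$. So the vector $p_0 = (Q_0,
E)$ in the direct sum has stabilizer $U$. As the action is algebraic,
the orbit $G p_0$ is locally closed and homeomorphic to $G/U$. The point
$g p_0$ is fixed by $U$ if and only if $g$ normalizes $U$, and the
identity component of the normalizer is $AN = (AV)U$. So the fixed
points of $U$ in $\overline{G p_0}$ which are close to $p_0$ have the
form $b p_0$, with $b \in AV$ close to the identity.

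\section{Returns of horocycles to a compact set}

In this section we use Proposition \ref{halfplane} to find bounded
geodesic rays in every plane, and from these we obtain returns of
horocycles at prescribed scales.

\begin{lemma}\label{rays}
There is a constant $R_0$ with the following property. For any $R \ge
0$ and any non-empty open interval $J$, there is a constant $L$ such
that if $D(x) \le R$, then there is a $t \in J$ with
\[
D(x u_t a_{-s}) \le R_0 \quad \text{for all } s \ge L .
\]
\end{lemma}

\begin{proof}
Let $J'$ be a non-empty open interval, and let $s' \ge 0$. The points
$u_t a_{-s} o$, with $t \in J'$ and $s \ge s'$, form the region $J'
\times (0, e^{-s'}]$, which contains a half-plane. So by Proposition
\ref{halfplane}, for every frame $x$ there are such $t$ and $s$ with
$D(x u_t a_{-s}) < 1$. This inequality is open in $x$. By compactness,
there is a constant $L(R, J', s')$ such that we may take $s \le L(R,
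J', s')$ whenever $D(x) \le R$.

Let $L_1 = L(1, (0,1), 1)$, and suppose first that $D(x_0) \le 1$.
Choose inductively $t_k \in (0,1)$ and $s_k \in [1, L_1]$ so that $x_k
= x_{k-1} u_{t_k} a_{-s_k}$ has $D(x_k) < 1$. Then $x_k = x_0
u_{\tau_k} a_{-\sigma_k}$, where
\[
\sigma_k = s_1 + \dots + s_k \quad \text{and} \quad
\tau_k = \sum_{j=1}^k e^{-\sigma_{j-1}} t_j .
\]
The $\tau_k$ converge to some $\tau \in (0,2)$, and $0 \le \tau -
\tau_k \le 2 e^{-\sigma_k}$. So for each $k \ge 0$ the frame $x_0
u_\tau a_{-\sigma_k}$ equals $x_k u_c$ for some $c \in [0,2]$. It
follows that $D(x_0 u_\tau a_{-s}) \le 3 + L_1$ for all $s \ge 0$, and
we set $R_0 = 3 + L_1$.

In general, choose $J'$ and $s'$ with $J' + [0, 2e^{-s'}] \subset J$,
and let $L = L(R, J', s')$. Pick $t_0 \in J'$ and $s_0 \in [s', L]$
such that $x_0 = x u_{t_0} a_{-s_0}$ has $D(x_0) < 1$, and let $\tau$
be as above. Then $t = t_0 + e^{-s_0} \tau$ has the required property.
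\end{proof}

From now on we write $W = W_{R_0}$.

\begin{lemma}\label{returns}
For any $R \ge 0$ and any bounded non-empty open interval $J$, there is
a constant $R'$ with the following property. Let $x_n$ be frames, and
let $T_n \ge 1$ be numbers tending to infinity, such that $D(x_n
a_{\log T_n}) \le R$. Then there are $t_n \in T_n J$ such that
\begin{enumerate}
\item $D(x_n u_{t_n} a_s) \le R'$ for $0 \le s \le \log T_n$,
\item a subsequence of $x_n u_{t_n}$ converges to a frame in $W$, and
\item if $x_n \in W_R$, then $x_n u_{t_n} \in W_{R'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma_n = \log T_n$ and $c = \sup_{t \in J} |t|$. Let $\tau_n \in
J$ be given by Lemma \ref{rays} for the frame $x_n a_{\sigma_n}$, and
set $t_n = T_n \tau_n$. Then
\[
x_n u_{t_n} a_s = x_n a_{\sigma_n} u_{\tau_n} a_{s - \sigma_n}
= x_n a_s u_{\tau_n e^{\sigma_n - s}} .
\]
The value of $D$ at this frame is at most $R_0$ for $s \le \sigma_n -
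L$, which gives (2). It is at most $R + c + L$ for $\sigma_n - L \le s
\le \sigma_n$. If $x_n \in W_R$, it is at most $R + c$ for $s \ge
\sigma_n$. So we may take $R' = \max \{ R_0, R + c + L \}$.
\end{proof}

By (2), the closure of a horocycle which is not escaping meets $W$. In
particular, a closed $U$-invariant set meets $W$ if it contains a
bounded frame. A non-empty closed $AU$-invariant set also meets $W$, as
we may take $x_n = x a_{-\log T_n}$ for any frame $x$ in the set. The
next lemma will be our main way of proving density.

\begin{lemma}\label{halfline}
Let $Z$ and $X$ be closed $U$-invariant sets, and suppose that $Z$
contains a bounded frame. If $Z v_r \subset X$ for all $r$ in a
half-line, then $X = \cF$.
\end{lemma}

\begin{proof}
Choose $r_n$ in the half-line with $|r_n| \to \infty$. The set $Z
v_{r_n}$ is closed, $U$-invariant and contains a bounded frame, so it
contains some $w_n \in W$. Pass to a subsequence with $w_n \to w \in
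W$. For each $z \in \C$ we have $w_n n_z \in X$ for large $n$. Hence
$wN \subset X$, and Theorem \ref{horosphere} applies.
\end{proof}

\section{Minimal sets and invariance under the geodesic flow}

We now produce sets which are invariant under $AU$, and show that they
are either everything or lie in closed planes. The first lemma will be
used with two different choices of $\cB$.

\begin{lemma}\label{minimal}
Let $X \ne \cF$ be a closed $U$-invariant set. Let $\cB$ be an
$AN$-invariant set of bounded frames which meets $X$, such that $X \cap
\cB \cap W_R$ is compact for every $R$. Then there is a closed
$AU$-invariant set $Z$ which meets $\cB$, and an element $v \in V$,
such that $Zv \subset X$, and $\overline{zU} = Z$ for every $z \in Z
\cap \cB$.
\end{lemma}

\begin{proof}
Let $W' = X \cap \cB \cap W$, and let $z \in X \cap \cB$. If we apply
Lemma \ref{returns} to the constant sequence $x_n = z$, then the frames
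$z u_{t_n}$ lie in the compact set $X \cap \cB \cap W_{R'}$. So the
limit in part (2) of that lemma lies in $W'$, and in particular
$\overline{zU}$ meets $W'$.

As $W'$ is compact, Zorn's lemma gives a set $Z$ which is minimal among
the closed $U$-invariant subsets of $X$ meeting $W'$. By the previous
paragraph, $\overline{zU} = Z$ for every $z \in Z \cap \cB$. Let $G_Z$
be the closed subgroup $\{ b \in AV \mid Zb = Z \}$. If $z \in Z \cap
\cB$ and $b \in AV$ satisfy $zb \in Z$, then $Zb = \overline{zbU} = Z$,
so $b \in G_Z$.

We claim that $G_Z$ is not discrete. Take $z_0 \in Z \cap \cB$. By
Lemma \ref{returns} there are times $c_n \to \infty$ such that $z_0
u_{c_n}$ converges to some $z \in Z \cap \cB$. Write $z_0 u_{c_n} = z
g_n$, with $g_n \to 1$. If infinitely many $g_n$ lie in $U$, then $z_0$
is fixed by some $u_c \ne 1$. Then $z_0 a_s$ is fixed by $u_{c e^{-s}}$
for all $s$, which is impossible as $z_0$ is bounded and $\Gamma$ is
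discrete. If infinitely many $g_n$ lie in $AN \setminus U$, then $g_n
\in b_n U$ for non-trivial $b_n \to 1$ in $AV$. These lie in $G_Z$,
which proves the claim in this case.

Otherwise, $g_n p_0$ is not fixed by $U$ for large $n$. Apply Lemma
\ref{drift} to $g_n p_0 \to p_0$, with $\e$ small, and choose an open
interval $J \subset (-1,1)$ such that $\phi \ne p_0$ on $\overline J$.
By Lemma \ref{returns}, after passing to a subsequence, there are $t_n
\in T_n J$ with $z u_{t_n} \to z' \in Z \cap \cB$ and $t_n / T_n \to
\tau \in \overline J$. Then $u_{-t_n} g_n p_0$ converges to $\phi(\tau)
= b p_0$, for a non-trivial $b \in AV$. So there are $t'_n$ with
$u_{-t_n} g_n u_{t'_n} \to b$, and
\[
z' b = \lim z g_n u_{t'_n} \in Z .
\]
Thus $b \in G_Z$. As $b$ is arbitrarily close to the identity for small
$\e$, the claim follows.

Therefore $G_Z$ contains a one-parameter subgroup of $AV$. This is
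either $V$, or $v^{-1} A v$ for some $v \in V$. The first case is ruled
out by Lemma \ref{halfline}. In the second case, the set $Z v^{-1}$ has
the required properties.
\end{proof}

The next step is the counterpart for degenerate manifolds of the main
theorem of \cite{MMO2}; compare also \cite{Mj2}.

\begin{lemma}\label{planes}
If $xH$ is not dense in $\cF$, then it is closed.
\end{lemma}

\begin{proof}
Apply Lemma \ref{minimal} to $X = \overline{xH}$, with $\cB$ the set of
all bounded frames. Both $Z$ and $X$ are $A$-invariant, so an inclusion
$Z v_r \subset X$ implies that $Z v_{e^s r} \subset X$ for all $s$. By
Lemma \ref{halfline},
\begin{equation}\label{eq:notranslate}
Z v_r \subset X \quad \text{implies} \quad r = 0 .
\end{equation}
In particular $Z \subset X$. Let $z \in Z$ be bounded.

We claim that $zH$ is open in $X$. If not, there are non-zero $\xi_n
\to 0$ in $\fr$ with $z \exp(\xi_n) \in X$. As $\overline{zU} = Z$,
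\eqref{eq:notranslate} shows that $\xi_n \notin \R E$. Let $T_n$ and
$q(\tau) E$ be given by Lemma \ref{drift}, and choose a bounded open
interval $J$ with $q \ne 0$ on $\overline J$. By Lemma \ref{returns},
after passing to a subsequence, there are $t_n \in T_n J$ with $z
u_{t_n} \to z' \in Z \cap W$ and $t_n / T_n \to \tau \in \overline J$.
Then
\[
z \exp(\xi_n) u_{t_n} = z u_{t_n} \exp( \Ad(u_{-t_n}) \xi_n )
\to z' v_{q(\tau)} .
\]
As $\overline{z'U} = Z$, we obtain $Z v_{q(\tau)} \subset X$. This
contradicts \eqref{eq:notranslate}, and proves the claim.

As $xH$ is dense in $X$, it follows that $xH = zH$. The set $ZH = Z
\cdot \PSO(2)$ is closed, so $X = ZH$. Suppose that $X \ne zH$. Then $Z
\setminus zH$ is a non-empty closed $AU$-invariant set, so it contains
a bounded frame. The $U$-orbit of this frame is dense in $Z$, which is
absurd as $z \in Z$.
\end{proof}

\begin{proposition}\label{AU}
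Let $Z$ be a closed $AU$-invariant set. If $Z$ contains a frame whose
$H$-orbit is not closed, then $Z = \cF$.
\end{proposition}

\begin{proof}
The set $ZH = Z \cdot \PSO(2)$ is closed, so $ZH = \cF$ by Lemma
\ref{planes}. Choose a frame $z_0$ tangent to a closed geodesic, so
that $z_0 a_l = z_0 m_\alpha$ for some $l > 0$ and some angle $\alpha$.
Let $U^- < H$ be the lower triangular unipotent subgroup, and let
$\iota \in H$ be the involution $z \mapsto -1/z$. Then $H = \iota AU
\cup U^- AU$. So for each $\theta$, either $z_0 m_\theta \iota \in Z$,
or $z_0 m_\theta u^- \in Z$ for some $u^- \in U^-$. In the second case
$Z$ contains the frames
\[
z_0 m_\theta u^- a_{-kl} = z_0 m_{\theta - k \alpha} \,
(a_{kl} u^- a_{-kl}) .
\]
Letting $k \to \infty$ along a sequence with $k \alpha \to 0$ modulo $2
\pi$, we find that $z_0 m_\theta \in Z$.

The circle is therefore covered by the two closed sets $\{ \theta \mid
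z_0 m_\theta \iota \in Z \}$ and $\{ \theta \mid z_0 m_\theta \in Z
\}$, and one of them has an interior point. As $m_\theta \iota = \iota
m_{-\theta}$, in either case there is a frame $z_1$ tangent to the
closed geodesic with $z_1 m_\theta \in Z$ for all small $\theta$. This
frame is bounded, so by Lemma \ref{returns} there are $t_k \to \infty$
with $z_1 u_{t_k} \to w \in W$. Given $r \in \R$, the numbers $\zeta_k
= t_k (e^{ir/t_k} - 1)$ converge to $ir$, and so
\[
z_1 m_{r/t_k} u_{t_k} = z_1 u_{t_k} n_{\zeta_k} m_{r/t_k} \to w v_r .
\]
Hence $wN \subset Z$, and $Z = \cF$ by Theorem \ref{horosphere}.
\end{proof}

\section{Isolation of closed planes}

We next show that if a horocycle in a proper closed invariant set comes
close to a closed plane, then it stays close on every scale up to which
its geodesic ray remains in a compact set.

\begin{lemma}\label{isolation}
Let $X \ne \cF$ be a closed $U$-invariant set, and let $x_n \in X$
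converge to a frame in $yHv$, where $yH$ is a closed plane and $v \in
V$. Suppose that there are $R$ and $s_n \in (0, \infty]$ such that
$D(x_n a_s) \le R$ for $0 \le s < s_n$. Then for large $n$ we may write
$x_n = y_n \exp(\xi_n) v$, with $y_n \in yH$ and $\xi_n \in \fr$, in
such a way that
\[
\sup_{|t| < e^{s_n}} \| \Ad(u_{-t}) \xi_n \| \to 0 .
\]
\end{lemma}

\begin{proof}
After translating by $v^{-1}$ and increasing $R$, we may assume that $v
= 1$. Write $x_n = y_n \exp(\xi_n)$, with $y_n \in yH$ and $\xi_n \to
0$. Suppose that along a subsequence the supremum exceeds some $\e >
0$. After passing to a further subsequence, Lemma \ref{drift} gives
$T_n \to \infty$, with $T_n < e^{s_n}$, and a non-constant real
polynomial $q$, such that $\Ad(u_{-T_n \tau}) \xi_n \to q(\tau) E$
locally uniformly in $\tau$.

Let $J$ be any bounded non-empty open interval. As $D(x_n a_{\log T_n})
\le R$, Lemma \ref{returns} gives $t_n \in T_n J$ such that, along a
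subsequence, $x_n u_{t_n} \to w \in X \cap W$ and $t_n / T_n \to \tau
\in \overline J$. Now
\[
x_n u_{t_n} = y_n u_{t_n} \exp( \Ad(u_{-t_n}) \xi_n ),
\]
and $yH$ is closed, so $w \in yH v_{q(\tau)}$. In particular $yH$
contains a bounded frame, and $yH v_{q(\tau)} \subset X$ by Lemma
\ref{closedplane}. The set of $\tau$ for which this inclusion holds is
closed, and it is dense as $J$ was arbitrary. So it is all of $\R$. As
$q(\R)$ contains a half-line, Lemma \ref{halfline} gives $X = \cF$, a
contradiction.
\end{proof}

Let $\cP$ be the union of the sets $yHV$, over all closed planes $yH$.
As $HV = HAN$, the set $\cP$ is $AN$-invariant.

\begin{proposition}\label{bounded}
If $X \ne \cF$ is a closed $U$-invariant set, then every bounded frame
in $X$ lies in $\cP$.
\end{proposition}

\begin{proof}
Let $\cB$ be the $AN$-invariant set of bounded frames outside $\cP$.
Suppose that $x_n \in X \cap W_R$ converge to a frame in $\cP$, and
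apply Lemma \ref{isolation} with $s_n = \infty$. For large $n$ the
polynomial $t \mapsto \Ad(u_{-t}) \xi_n$ is bounded, hence constant. So
$\xi_n \in \R E$, and $x_n \in \cP$. This shows that $X \cap \cB \cap
W_R$ is closed, and therefore compact.

If $\cB$ meets $X$, then Lemma \ref{minimal} gives a closed
$AU$-invariant set $Z$, with $Zv \subset X$, which contains a frame $z
\notin \cP$. The orbit $zH$ is not closed, so $Z = \cF$ by Proposition
\ref{AU}. This contradicts $X \ne \cF$.
\end{proof}

We can now prove the first two theorems.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X = \overline{xU}$ is not $\cF$. Choose $s_n \to \infty$
with $D(x a_{s_n})$ bounded. By Lemma \ref{returns} with $J = (0,1)$,
there are $t_n \in (0, e^{s_n})$ such that the frames $x_n = x u_{t_n}$
satisfy $D(x_n a_s) \le R'$ for $0 \le s \le s_n$. After passing to a
subsequence, they converge to a frame in $X \cap W$. By Proposition
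\ref{bounded}, the limit lies in $yHv$ for some closed plane $yH$ and
some $v \in V$. Write $x_n = y_n \exp(\xi_n) v$ as in Lemma
\ref{isolation}. Then
\[
x v^{-1} = x_n u_{-t_n} v^{-1}
= y_n u_{-t_n} \exp( \Ad(u_{t_n}) \xi_n ),
\]
and the last factor tends to the identity. As $yH$ is closed, we
conclude that $x \in yHv$. So $X = yHv$, by Lemma \ref{closedplane}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
If $xU$ is not escaping, then its closure contains a frame $w \in W$,
by Lemma \ref{returns}. Now apply Theorem \ref{main} to $w$.
\end{proof}

\begin{remark}\label{sharp}
Take a closed hyperbolic $3$-manifold which contains an immersed closed
totally geodesic surface. By Agol \cite{Ago}, we may assume that it
fibers over the circle, and we let $M$ be the corresponding infinite
cyclic cover. Every closed surface subgroup of the fiber group has
finite index in it, and so is not Fuchsian. Hence the geodesic surface
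lifts to a closed plane which is the unit tangent bundle of a
$\Z$-cover of a closed surface. This contains horocycles which are
neither closed nor dense in it, and whose closures are described by
Farre, Landesberg and Minsky \cite{FLM}. So Ratner's theorem can fail
at frames which are not conical.
\end{remark}

\section{Random doubly degenerate manifolds}

We first recall the facts which we need. Let $\EL$ be the space of
ending laminations of $S$. Each ordered pair of distinct points of
$\EL$ is the pair of ending laminations of a doubly degenerate
representation $\rho \colon \pi_1 S \to G$, which is unique up to
conjugacy \cite{BCM}. The resulting map to the character variety is
$\Mod(S)$-equivariant and continuous \cite{LS}, and every doubly
degenerate representation without parabolics is in its image.

By Kaimanovich and Masur \cite{KM}, almost every bi-infinite sample
path converges to a pair of distinct points of $\EL$. The law of this
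pair is $\check\nu \times \nu$, where $\nu$ and $\check\nu$ are the
hitting measures of the random walk and of the reflected random walk.
As the support of $\mu$ generates $\Mod(S)$ as a semigroup, both
measures are quasi-invariant. As every orbit in $\EL$ is dense, both
have full support. Kaimanovich's double ergodicity theorem \cite{Kai}
implies that every measurable equivariant map from $(\EL \times \EL,
\check\nu \times \nu)$ to a separable unitary representation of
$\Mod(S)$ is constant almost everywhere.

\begin{lemma}\label{nonreal}
For every non-trivial $\gamma \in \pi_1 S$, there is a doubly
degenerate representation $\rho$ without parabolics such that $\tr^2
\rho(\gamma)$ is not real.
\end{lemma}

\begin{proof}
Suppose not. Choose a simple closed curve $\alpha$ whose intersection
number $k$ with $\gamma$ is positive, and let $T_\alpha$ be the Dehn
twist about $\alpha$. Let $\rho$ be any doubly degenerate
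representation without parabolics. Then so is $\rho \circ T_\alpha^n$,
and hence $\tr^2 \rho(T_\alpha^n \gamma)$ is real for all $n$.

The class $T_\alpha^n \gamma$ is represented by $\alpha_1^n \cdots
\alpha_k^n \gamma$. Here the $\alpha_j$ are conjugates of $\alpha^{\pm
1}$, whose axes in the universal cover of $S$ are successive lifts of
$\alpha$ crossing the axis of $\gamma$. Set $\alpha_{k+1} = \gamma
\alpha_1 \gamma^{-1}$. Represent $\rho(\alpha_j)$ by the matrix $\kappa
\Pi_j + \kappa^{-1} (1 - \Pi_j)$, where $|\kappa| > 1$ and $\Pi_j$ is a
projection of rank one. Then
\[
\tr^2 \rho(T_\alpha^n \gamma) = \kappa^{2kn} (c^2 + o(1)), \quad
\text{where } c = \pm \tr( \Pi_1 \cdots \Pi_k \, \rho(\gamma) ) .
\]
The number $c$ vanishes only if, for some $j \le k$, the repelling
fixed point of $\rho(\alpha_j)$ is the attracting fixed point of
$\rho(\alpha_{j+1})$. This does not happen, as $\alpha_j$ and
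$\alpha_{j+1}$ do not commute, and $\rho$ is discrete and faithful.
Taking ratios of successive terms, we see that $\kappa^{2k}$ is real.
So for every such $\rho$, the imaginary part of the complex length of
$\rho(\alpha)$ is a multiple of $\pi / k$.

Now choose a pseudo-Anosov map $f$ such that $\alpha$ and $f(\alpha)$
fill $S$. The complement of $\alpha$ in the mapping torus of $f$ is
hyperbolic \cite{LoM}. The mapping torus of $T_\alpha^n f$ is its $\pm
1/n$ Dehn filling, with the longitude taken parallel to the fiber. By
Thurston's Dehn surgery theorem \cite{Thu}, for large $n$ this filling
is hyperbolic, and the logarithmic holonomies $\mathsf{m}_n$ and
$\mathsf{l}_n$ of the meridian and longitude satisfy $\mathsf{m}_n \pm
n \mathsf{l}_n = 2 \pi i$ and $\mathsf{m}_n \to 0$. The fiber group is
doubly degenerate without parabolics, and in it $\alpha$ has complex
length $\pm (2 \pi i + o(1))/n$. For large $n$ the imaginary part of
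this is not a multiple of $\pi/k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{random}]
Push $\check\nu \times \nu$ forward to the character variety, which we
regard as a real algebraic set on which $\Mod(S)$ acts algebraically.
Let $\gamma \in \pi_1 S$ be non-trivial, and suppose that the real
algebraic subset $\{ \tr^2 \rho(\gamma) \in \R \}$ has positive
measure. Among its real algebraic subsets of positive measure, choose a
minimal one $\cV$. By quasi-invariance, no translate of $\cV$ has a
proper real algebraic subset of positive measure. So distinct
translates meet in null sets.

Send a point to the indicator function of the set of translates of
$\cV$ which contain it. This defines, almost everywhere, an equivariant
map to $\ell^2(\Mod(S) \cdot \cV)$. By double ergodicity this map is
constant, so $\cV$ has full measure. By continuity and full support,
$\cV$ contains every doubly degenerate representation without
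parabolics. This contradicts Lemma \ref{nonreal}.

As $\pi_1 S$ is countable, almost surely no non-trivial element of
$\pi_1 M_\omega$ is conjugate into $H$. A closed plane has non-trivial
stabilizer, by Lemma \ref{closedplane}, so $M_\omega$ has no closed
planes.

A dense horocycle exits both ends. If $xU$ is not dense, then it is
escaping, by Theorem \ref{criterion}. So for some $s > 0$ the
projection of $xUa_s$ is disjoint from $S \times \{0\}$, and being
connected it lies on one side of this surface. The projection of $xU$
lies within distance $s$ of that side, so it does not exit the other
end.
\end{proof}

\section{Half-planes in degenerate manifolds}\label{section:halfplane}

It remains to prove Proposition \ref{halfplane}. We begin by recalling
the Cannon--Thurston map. Let $\Gamma_0$ be a geometrically finite
Kleinian group which uniformizes the relative compact core of $M$, with
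the same parabolic elements as $\Gamma$. Let $\Lambda_0$ be its limit
set, and let $o_0$ be a point in the convex hull of $\Lambda_0$. We
identify $\Gamma$ with $\Gamma_0$ as an abstract group, and topologize
$\Gamma \cup \Lambda_0$ as the compact space $\Gamma_0 o_0 \cup
\Lambda_0$.

Each degenerate end of $M$ faces a surface $\Sigma$ in the boundary of
the core, and has an ending lamination $\lambda$, which is minimal and
fills $\Sigma$. This lamination is realized by a pleated surface in
$\Gamma_0 \backslash \HH^3$. See \cite{Thu} for incompressible
$\Sigma$, and \cite{Can, Ota, Lec} for compressible $\Sigma$, in which
case $\lambda$ lies in the Masur domain. So each leaf of the lift
$\widetilde\lambda$ of $\lambda$ to the universal cover of $\Sigma$ has
two endpoints in $\Lambda_0$, which depend continuously and $\pi_1
\Sigma$-equivariantly on the leaf. We call such a pair of endpoints,
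for any end, or a translate of such a pair under $\Gamma_0$, a
\emph{leaf pair}. Our standing assumption on cusps is made so that we
can quote the following result.

\begin{theorem}[Mj \cite{Mj1}]\label{CT}
The orbit map $\gamma \mapsto \gamma o$ extends to a continuous
equivariant map $\Psi \colon \Gamma \cup \Lambda_0 \to \HH^3 \cup S^2$.
Two points of $\Lambda_0$ have the same image if and only if they are
joined by a finite chain in which consecutive points form leaf pairs.
\end{theorem}

We also need to know that $\Gamma$ is coarsely locally connected at the
points of $\Lambda_0$ which are not parabolic. For a finite set $\Theta
\subset \Gamma$, a \emph{$\Theta$-path} is a finite sequence in
$\Gamma$ in which each term is obtained from the previous one by right
multiplication by an element of $\Theta$.

\begin{lemma}\label{paths}
There is a finite set $\Theta \subset \Gamma$ with the following
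property. If $\gamma_n$ and $\gamma'_n$ converge to the same
non-parabolic point $p \in \Lambda_0$, then they are joined by
$\Theta$-paths which converge uniformly to $p$.
\end{lemma}

\begin{proof}
Remove from the convex hull of $\Lambda_0$ an invariant family of open
horoballs at the parabolic points, with disjoint closures. Choose them
so small that they miss $o_0$, and so that the hull meets each boundary
horosphere in a connected set, namely a line, a strip or a plane. The
group $\Gamma_0$ acts cocompactly on the remaining set $Y$, so every
point of $Y$ is within some fixed distance $d$ of $\Gamma_0 o_0$.

The geodesic segments $[\gamma_n o_0, \gamma'_n o_0]$ converge to $p$.
In the ball model, only finitely many horoballs have Euclidean diameter
larger than a given positive number, and none has $p$ in its closure.
So the horoballs met by these segments also converge to $p$. Replacing
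each passage through a horoball by a path on its boundary, we obtain
paths in $Y$ which converge to $p$. We may therefore take $\Theta$ to
be the set of elements which move $o_0$ by at most $2d + 1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{halfplane}]
Let $K$ be the image in $M$ of the geodesic segments $[o, \gamma o]$,
for $\gamma \in \Theta$, and let $\widetilde K$ be its preimage in
$\HH^3$. Suppose that a half-plane $Q$ is disjoint from $\widetilde K$.
Let $P$ be the plane containing $Q$, and let $C$ be its circle at
infinity. Call the two open half-spaces bounded by $P$ positive and
negative, and let $D^+$ and $D^-$ be their closed discs at infinity.
Choose a point $\zeta$ in the interior of the arc at infinity of $Q$
which is not a parabolic fixed point of $\Gamma$. By equivariance, no
point of $\Psi^{-1}(\zeta)$ is parabolic.

We first give a sign to each $p \in \Psi^{-1}(\zeta)$. We claim that
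for all $\gamma$ in some neighbourhood of $p$, the points $\gamma o$
lie in the same open half-space. Otherwise there are $\gamma_n,
\gamma'_n \to p$ such that $\gamma_n o$ is not in the positive
half-space, and $\gamma'_n o$ is not in the negative half-space. By
Lemma \ref{paths} and the continuity of $\Psi$, these points are joined
by paths in $\widetilde K$ which converge to $\zeta$. Each of these
paths meets $P$, and so for large $n$ it meets $Q$. This contradiction
proves the claim. We call $p$ positive or negative according to the
half-space. By continuity, $\Psi$ maps a neighbourhood in $\Lambda_0$
of a positive point into $D^+$, and a neighbourhood of a negative point
into $D^-$.

As the limit set of $\Gamma$ is the whole sphere, the orbit $\Gamma o$
accumulates at $\zeta$ from both half-spaces. So $\Psi^{-1}(\zeta)$
contains points of both signs, and by Theorem \ref{CT} it contains a
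leaf pair consisting of a positive point and a negative point. After
replacing $Q$ by a translate, we may assume that these are the
endpoints of a leaf $\ell_0$ of $\widetilde\lambda$, for an ending
lamination $\lambda$ on a surface $\Sigma$. For each leaf $\ell$ of
$\widetilde\lambda$, let $\Phi(\ell) \in S^2$ be the common image of
its two endpoints. The map $\Phi$ is continuous and $\pi_1
\Sigma$-equivariant. For every leaf $\ell$ close to $\ell_0$ we have
\[
\Phi(\ell) \in D^+ \cap D^- = C .
\]

So some non-empty open set of leaves is mapped by $\Phi$ into a set $F$
which is either a round circle or a point. We choose $F$ to be a point
if this is possible. After shrinking the open set, we may assume that
it consists of the leaves which cross a lift $\widetilde\beta$ of an
embedded arc $\beta \subset \Sigma$, transverse to $\lambda$ and with
endpoints off $\lambda$. Suppose that $\gamma \in \pi_1 \Sigma$, and
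that some leaf crosses both $\widetilde\beta$ and $\gamma
\widetilde\beta$. Then an open set of leaves does so, and $\Phi$ maps
this set into $F \cap \gamma F$. If $F$ is a point, then $\gamma F =
F$. If $F$ is a circle and $\gamma F \ne F$, then $F \cap \gamma F$ is
finite, so $\Phi$ is constant on a smaller open set, contrary to the
choice of $F$. Thus $\gamma F = F$ in both cases.

These elements $\gamma$ generate $\pi_1 \Sigma$. Indeed, every
half-leaf of $\lambda$ meets $\beta$, so $\beta$ cuts $\lambda$ into
finitely many parallel families of arcs. Consider the graph formed by
$\beta$ and one arc from each family. As $\lambda$ fills $\Sigma$, the
complementary regions of this graph are discs or peripheral annuli, so
the graph carries $\pi_1 \Sigma$. Each of its arcs lifts to a leaf
segment from $\widetilde\beta$ to $\gamma \widetilde\beta$, where
$\gamma$ is the corresponding generator.

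Therefore the image $\Gamma_\Sigma$ of $\pi_1 \Sigma$ in $\Gamma$
preserves a point or a circle. So it is elementary, or has a Fuchsian
subgroup of index at most two, and as it is finitely generated it is
geometrically finite. However, a neighbourhood of the degenerate end
facing $\Sigma$ lifts isometrically to $\Gamma_\Sigma \backslash
\HH^3$, and so this manifold has a degenerate end. This contradiction
completes the proof.
\end{proof}

\end{document}
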